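\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\bN}{\mathbf N}
\newcommand{\by}{\mathbf y}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}

\title{Manin's Conjecture for Multilinear Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

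\begin{document}

\begin{abstract}
Let $n\ge d\ge3$, and let $X\subset(\PP^{n-1})^d$ be a smooth hypersurface over
$\Q$ of multidegree $(1,\ldots,1)$. We prove that an explicit dense open subset
$U\subset X$ satisfies
\[
\#\{x\in U(\Q):H(x)\le B\}\sim c_XB(\log B)^{d-1},
\]
where $H$ is the anticanonical height and $c_X$ is Peyre's constant. This
settles the Manin--Peyre conjecture for these varieties. Arguments based on Weyl
differencing need $n$ to be exponential in $d$. The proof gives each block of
variables a Gaussian weight, which turns the count into a Laplace transform, and
then compresses an arbitrary box to a nearly cubical one without losing a
constant factor.
\end{abstract}

\maketitle

\section{Introduction}

Let $F(x_1,\ldots,x_d)$ be a form with integer coefficients that is linear in
each of the blocks $x_1,\ldots,x_d\in\Z^n$, and put
\[
X=\{F=0\}\subset(\PP^{n-1})^d.
\]
Expanding along the $i$th block gives $F=x_i\cdot C_i$, where the
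\emph{cofactor vector} $C_i$ depends only on the other blocks. A multilinear
form is \emph{smooth} if its cofactor vectors have no common complex zero in
which every block is nonzero. Thus a linear form is smooth when it is nonzero,
a bilinear form is smooth when its matrix is invertible, and $F$ is smooth when
$X$ is a smooth hypersurface.

For smooth $F$ and $n,d\ge3$, the variety $X$ is Fano of Picard rank $d$.
Representing a rational point by primitive integer vectors and using the
Euclidean norm, we obtain the anticanonical height
\[
H(x)=\prod_{i=1}^d\|x_i\|^{n-1}.
\]
The conjecture of Manin \cite{FMT89}, with the constant $c_X$ of Peyre
\cite{Pey95}, predicts that $X$ has $(c_X+o(1))B(\log B)^{d-1}$ rational points
of height at most $B$ once accumulating subsets are removed. Some removal can be
necessary: above a rational zero of $C_i$, the variety $X$ contains a whole
$\PP^{n-1}$, which carries about $B^{n/(n-1)}$ such points.

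For $d=2$, the hypersurface is a flag variety and the conjecture is known
\cite{FMT89,Thu93}. Blomer and Br\"udern treated diagonal multihomogeneous
equations \cite{BB18}, and Schindler treated biprojective hypersurfaces in many
variables \cite{Sch16}. Mignot proved the conjecture for smooth trilinear forms
when the three factors have dimension at least $28$ \cite{Mig15}. The results
for general forms use Weyl differencing as in Birch's theorem \cite{Bir62},
which costs a number of variables exponential in the degree. Smaller dimensions
have been reached in particular biprojective families, as in \cite{BHB20}; see
\cite{BV26} for recent upper bounds. For forms in a single block of variables,
Birch's theorem has recently been improved over $\Q$ \cite{DW26} and over
function fields \cite{HL26}. We know of no earlier result for all smooth
multilinear forms with $n$ subexponential in $d$.

We need only $n\ge d$. Let $U\subset X$ be the set of points such that, for every
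nonempty proper subset $I\subset\{1,\ldots,d\}$, substituting the blocks
$(x_i)_{i\in I}$ into $F$ leaves a smooth form in the other blocks. This set is
open and dense by Lemma~\ref{lem:geometry}.

\begin{theorem}[Manin--Peyre for multilinear hypersurfaces]
\label{thm:main}
Let $n\ge d\ge3$ and let $F$ be smooth. For every nonempty Zariski-open subset
$V\subseteq U$, as $B\to\infty$,
\begin{equation}\label{eq:main}
\#\{x\in V(\Q):H(x)\le B\}=(c_X+o(1))\,B(\log B)^{d-1},
\end{equation}
where $c_X>0$ is Peyre's constant.
\end{theorem}

The condition $n\ge d$ is a natural boundary. A cube of side $N$ should contain
about $N^{d(n-1)}$ nontrivial zeros of $F$, while about $N^{n(d-1)}$ zeros have a
vanishing block. When $n<d$ the trivial zeros dominate, and we have no result in
that range. The proof also gives no rate for the $o(1)$ term. For $d=3$, the
only case left out is $n=2$, where $X$ is a del Pezzo surface of degree six.
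These surfaces are toric and are covered by \cite{BT98}. In the other trilinear
cases the open set has a simple description.

\begin{corollary}[Trilinear hypersurfaces]
Let $F$ be a smooth trilinear form with $n\ge3$, and let $T_i(x_i)$ be the matrix
of the bilinear form obtained by fixing $x_i$. The rational points of $X$ with
$H(x)\le B$ and $\det T_1(x_1)\det T_2(x_2)\det T_3(x_3)\ne0$ number
$(c_X+o(1))B(\log B)^2$.
\end{corollary}

\begin{proof}
The three determinant conditions are the conditions with $|I|=1$ in the
definition of $U$. They imply those with $|I|=2$, since an invertible matrix
sends nonzero vectors to nonzero vectors.
\end{proof}

\subsection{Proof motivation via Gaussian cofactor sums}
The region $H(x)\le B$ breaks into boxes $\|x_i\|\approx N_i$, and the power of
$\log B$ comes from boxes whose sides are very different. We need to count zeros
in all of these boxes. A loss of $(\max_iN_i)^\eps$ would already be too much.

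Our use of Gaussian positivity follows the work of Koehler and Leung \cite[Section~3]{KL26} for
anticoncentration of Gaussian permanents. They average over one Gaussian row,
which turns the characteristic function of the permanent into a Laplace transform
of its cofactor vector and so makes it nonnegative. They then compress an
arbitrary test vector to a single coordinate by one-sided comparisons. No
comparison loses a constant or an exponent, so the steps can be repeated until an
explicit benchmark is reached. Our main lattice comparison is similarly lossless. Their
compression uses the symmetry between columns, which a general form lacks; ours
acts on the side lengths of the box.

\begin{definition}[Gaussian zero sums]
Put $\rho_N(x)=e^{-\pi\|x\|^2/N^2}$. For a set $S\subseteq(\Z^n)^e$ and scales
$\bN=(N_1,\ldots,N_e)$, let
\[
Z(S;\bN)=\sum_{x\in S}\ \prod_{i=1}^eN_i^{-(n-1)}\rho_{N_i}(x_i).
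\]
We write $Z_G(\bN)$ when $S$ is the set of all integer zeros of a multilinear
form $G$. We write $Z^\circ(\bN)$ when $S$ consists of the zeros of $F$ with
nonzero blocks, and $Z_V(\bN)$ when these must also represent points of $V$. A
single scale $N$ stands for $(N,\ldots,N)$.
\end{definition}

Fix every block except $x_i$. If $C_i\ne0$, averaging over $x_i$ shows that its
contribution is the Laplace transform, at $N_i^2$, of a positive measure. The
contribution can therefore only grow when $N_i$ is lowered. It is at least the
mass of that measure at the origin, which is $\gcd(C_i)/\|C_i\|$. The local mean
of this mass is a product $\fS\fJ$ of local densities, and this is our benchmark.
Call a sequence of scales \emph{separated} if $\min_iN_i\to\infty$ and
$\min_{i\ne j}|\log(N_i/N_j)|\to\infty$.

\begin{theorem}[Gaussian scale comparison]
\label{thm:comparison}
Let $n\ge d\ge3$ and let $F$ be smooth. If $1\le N_1\le\cdots\le N_d$ and
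$1\le K\le N_2/N_1$, then
\begin{equation}\label{eq:compression}
Z_U(\bN)\le Z^\circ(N_1,KN_1,\ldots,KN_1)+O(1/K).
\end{equation}
Moreover, $Z_U(\bN)\ll1$ for all $\bN\in(0,\infty)^d$. Finally, for every nonempty
open $V\subseteq U$ and along every separated sequence,
\begin{equation}\label{eq:limit}
Z_V(\bN)\longrightarrow\fS\fJ.
\end{equation}
\end{theorem}

The coefficient $1$ in \eqref{eq:compression} is what reduces the problem to one
nearly cubical box. There we must show that cofactor vectors of unusually small
height contribute little, and we do so by contracting $F$ one block at a time.

Several ingredients are classical. The monotonicity for a single lattice is due
to Banaszczyk \cite{Ban93}, and shrinking one block at a time goes back to
Davenport \cite{Dav59}. Counting in the linear fibers follows
\cite{Thu93,BHB20}, and our sieve adapts the elimination argument of Ekedahl and
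Poonen \cite{Eke91,Poo03}. The passage from boxes to heights is a soft form of
the hyperbola method \cite{BB18}; see also \cite{Bon26}.

Section~\ref{sec:benchmark} describes the cofactor loci and relates the benchmark
to Peyre's constant. Section~\ref{sec:compression} proves the compression
inequality, and Section~\ref{sec:heights} controls the heights of cofactor
vectors. Section~\ref{sec:asymptotics} proves Theorems~\ref{thm:comparison}
and~\ref{thm:main}. Appendix~\ref{app:sieve} contains the sieve.

\subsection{Notation}
From now on $n\ge d\ge3$ and $F$ is smooth. Implied constants may depend on $F$
and on $\eps>0$, and $c$ denotes a positive constant that may change between
occurrences. For a nonzero integer vector or tensor $v$, let $g(v)$ be the
greatest common divisor of its entries and put $\hgt(v)=\|v\|/g(v)$. Write
\[
\by=(x_1,\ldots,x_{d-1}),\qquad C=C_d(\by),\qquad
F_k=F(x_1,\ldots,x_k,\,\cdot\,,\ldots,\,\cdot\,),
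\]
so that $F_0=F$ and $F_{d-1}=C$. Under $\Pr_N$ and $\E_N$, the blocks are
independent and uniform among integer vectors of norm at most $N$.

We use two standard point counts, for $N\ge1$. An affine variety of dimension
$r$ that is defined by equations of bounded degree has $O(N^r)$ integer points of
norm at most $N$, uniformly in the coefficients. We call this the \emph{dimension
bound}. If the variety is irreducible of degree $\delta$, Pila's theorem
\cite{Pil95} gives $O(N^{r-1+1/\delta+\eps})$, which is $O(N^{r-1/3})$ unless the
variety is linear. Summing over dyadic radii gives the same bounds for Gaussian
mass at scale $N$.

\section{Local interpretation of the benchmark}\label{sec:benchmark}

Smoothness of a multilinear form amounts to regularity of its cofactor vectors.
This supplies the geometric facts used later and the convergence of the local
densities.

\begin{lemma}[Cofactor loci]\label{lem:geometry}
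Let $G$ be a smooth $e$-linear form on $(\C^n)^e$, with $e\ge2$ and $n\ge3$.
\begin{enumerate}
\item[(a)] Each $C_i$ is a submersion at all of its zeros with nonzero blocks.
The affine locus $\{C_i=0\}$ has codimension $n$, and $x\mapsto G(x,\cdot)$ is
injective.
\item[(b)] The form $G(x,\cdot)$ is smooth for generic $x$.
\item[(c)] If $e\ge3$, the zeros of $C_i$ with nonzero blocks lie on an
irreducible nonlinear variety of dimension $n(e-2)$.
\item[(d)] Let $E\subset\C^n$ be a hyperplane. The set of
$(x_2,\ldots,x_{e-1})$ for which $G(\cdot,x_2,\ldots,x_{e-1},\cdot)$ has rank at
most one on $E\times\C^n$ has codimension at least $n-1$. It is empty if $e=2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the derivative of $C_i$ has rank less than $n$ at such a zero, some $x_i\ne0$
annihilates its image. This says that $C_j=0$ for every $j\ne i$, contrary to
smoothness. A vanishing block also has codimension $n$. If $G(x,\cdot)=0$ with
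$x\ne0$, then $C_e$ vanishes whenever $x_1\in\C x$, which has codimension only
$n-1$. This proves (a). Part (b) is generic smoothness for the projection of
$\{G=0\}$ to the first factor.

Let $e\ge3$, and let $Y\subset(\PP^{n-1})^{e-1}$ be defined by $C_1=0$. By (a),
it is a smooth complete intersection of $n$ ample divisors, of dimension
$(e-1)(n-1)-n\ge1$. It is therefore connected and irreducible. If its multicone
were linear, $Y$ would be a product of linear spaces, and its class would be a
monomial in the hyperplane classes $h_j$. But its class is $(h_2+\cdots+h_e)^n$,
which involves both $h_2^{n-1}h_3$ and $h_2h_3^{n-1}$. This proves (c).

For (d), the case $e=2$ holds because an invertible matrix has rank $n-1\ge2$ on
$E$. For $e\ge3$, let $Y'\supset Y$ be defined by the $n-1$ equations
$G(E,x_2,\ldots,x_e)=0$. Then $Y$ is an ample divisor on $Y'$, so it meets every
component. Since $Y$ is connected and $Y'$ is smooth along $Y$, the variety $Y'$
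is irreducible, of dimension $(e-2)(n-1)$. The projection forgetting $x_e$ maps it
onto $(\PP^{n-1})^{e-2}$ and is therefore generically finite. Above the locus in
(d), the fibers have dimension at least $n-2\ge1$. The preimage of that locus is
thus a proper subvariety of $Y'$, so the locus has codimension at least $n-1$.
\end{proof}

By (b), each condition defining $U$ is a nonempty open condition on a product of
factors onto which $X$ surjects. As $X$ is irreducible, $U$ is open and dense.

Let $\varpi(q)$ be the proportion of $\by$ modulo $q$ for which $q\mid C$. The two
factors of the benchmark are
\[
\fS=\sum_{q\ge1}\varphi(q)\varpi(q),\qquad
\fJ=\int_{\R^{n(d-1)}}\frac{e^{-\pi\|\by\|^2}}{\|C(\by)\|}\dd\by,
\]
where $\varphi$ is Euler's function.

\begin{lemma}[Local small-ball bounds]\label{lem:local}
We have $\varpi(q)\ll q^{-n+\eps}$, and for every fixed bounded set $\Omega$,
\[
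\vol\{\by\in\Omega:\|C(\by)\|\le\tau\}\ll_\Omega\tau^{n-\eps}\qquad(\tau>0).
\]
Both $\fS$ and $\fJ$ are finite and positive.
\end{lemma}

\begin{proof}
On the product of unit spheres, $C$ is a submersion at its zeros, because its
radial derivatives vanish there. Hence $\|C\|\le\tau$ has measure
$O(\min\{1,\tau^n\})=O(\tau^{n-\eps})$ on that product. Since
$\int_0^1r^{-(n-\eps)}r^{n-1}\dd r<\infty$, integrating over the radii gives the
volume bound.

Similarly, primitive blocks in $\Z_p^n$ satisfy $p^k\mid C$ with probability
$O(p^{-nk})$. For a fixed $p$ this follows from the implicit function theorem and
compactness. For all but finitely many $p$, the locus $C=0$ remains smooth of
codimension $n$ modulo $p$, and Hensel's lemma makes the constant uniform.
Summing over the valuations of the blocks gives
$\varpi(p^k)\le A_\eps p^{-(n-\eps)k}$, and $\varpi$ is multiplicative.

As $n\ge3$, the series $\fS$ converges. Polar coordinates and the bound on the
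spheres show that $\fJ$ converges. Positivity is clear.
\end{proof}

\begin{proposition}[Peyre's constant]\label{prop:peyre}
The numbers $\fS$ and $\fJ$ do not depend on which block is singled out. With
$\kappa=\pi^{-(n-1)/2}\Gamma(\frac{n-1}2)$,
\begin{equation}\label{eq:peyre}
c_X=\frac{1}{(d-1)!\,(n-1)^d}\cdot\frac{\fS\fJ}{\kappa^d\zeta(n-1)^d}.
\end{equation}
\end{proposition}

\begin{proof}
Consider the Leray measure $\mathrm dx/\mathrm dF$ on the affine variety $F=0$.
Integrating first over $x_d$ shows that $\fJ$ is the integral of
$e^{-\pi\|x\|^2}$ against this measure. In the same way, its $p$-adic mass on
integral points is
\[
\sigma_p=\lim_{k\to\infty}p^k\Pr(p^k\mid F)
=\lim_{k\to\infty}\E\gcd(p^k,C)=\sum_{j\ge0}\varphi(p^j)\varpi(p^j).
\]
Thus $\fS=\prod_p\sigma_p$, and both descriptions are symmetric in the blocks.

By the Lefschetz theorem, the geometric Picard group is freely generated by the
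hyperplane classes. For $n\ge3$, every line bundle on $(\PP^{n-1})^d$ has
vanishing $H^1$. So sections of line bundles on $X$ extend to the ambient space,
and the effective cone is the positive orthant. Since
$-K_X=\mathcal O(n-1,\ldots,n-1)$, Peyre's factor $\alpha(X)$ is the first
fraction in \eqref{eq:peyre}. The cohomological factor is $1$.

The local Tamagawa measures are the quotients of the Leray measures by the
scalings of the blocks. Their total masses $\omega_v$ therefore satisfy
\[
\fJ=\omega_\infty\Bigl(\int_\R|r|^{n-2}e^{-\pi r^2}\dd r\Bigr)^d=\kappa^d\omega_\infty,
\qquad
(1-p^{-1})^d\omega_p=(1-p^{-(n-1)})^d\sigma_p.
\]
The Tamagawa number $\omega_\infty\prod_p(1-p^{-1})^d\omega_p$ is then the second
fraction.
\end{proof}

\section{Gaussian scale compression}\label{sec:compression}

\subsection{Lattice comparison lemmas}
For a subgroup $\Lambda\subseteq\Z^n$, put
\[
\rho_N(\Lambda)=\sum_{x\in\Lambda}\rho_N(x),\qquad
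\theta_N(\Lambda)=N^{-(n-1)}\rho_N(\Lambda).
\]
For nonzero $v\in\Z^n$, let $\Lambda(v)=\Z^n\cap v^\perp$. This lattice has rank
$n-1$ and covolume $\hgt(v)$.

\begin{lemma}[Fourier-to-Laplace identity]\label{lem:laplace}
Let $\Lambda(v)^*$ be the dual lattice inside $v^\perp$. Then
\[
\theta_N(\Lambda(v))=\frac1{\hgt(v)}\sum_{\xi\in\Lambda(v)^*}e^{-\pi N^2\|\xi\|^2}.
\]
In particular, $\theta_N(\Lambda(v))$ decreases to $1/\hgt(v)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
We may assume that $v$ is primitive. By Poisson summation, the Gaussian
characteristic function of $x\cdot v$ is a sum of positive terms:
\[
N^{-n}\sum_{x\in\Z^n}\rho_N(x)e^{2\pi\mathrm it\,x\cdot v}
=\sum_{k\in\Z^n}e^{-\pi N^2\|k-tv\|^2}.
\]
Integrate over $t\in[0,1]$. The left side gives $N^{-1}\theta_N(\Lambda(v))$. On
the right, each class $k+\Z v$ unfolds to an integral over $\R$. This integral
equals $(N\|v\|)^{-1}e^{-\pi N^2\|\xi\|^2}$, where $\xi$ is the orthogonal
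projection of $k$ to $v^\perp$. These projections run once over $\Lambda(v)^*$.
\end{proof}

Call $\Lambda$ \emph{thick at $R$} if it contains $n-1$ independent vectors of
norm at most $R$, and \emph{thin at $R$} otherwise.

\begin{lemma}[Thick and thin lattices]\label{lem:thick}
Let $1\le L\le K$.
\begin{enumerate}
\item[(a)] If $\Lambda(v)$ is thick at $N/L$, then
$\theta_N(\Lambda(v))\le(1+O(1/L))/\hgt(v)$.
\item[(b)] Let $\Lambda$ be $\Lambda(v)$ or $\Z^n$, and suppose that it is thick
at $N/L$. If a polynomial $P$ does not vanish identically on $\Lambda$, then
$\rho_N(\Lambda\cap\{P=0\})\ll_{\deg P}\rho_N(\Lambda)/L$.
\item[(c)] If $\Lambda$ has rank at most $n-1$ and is thin at $N/L$, then
$\theta_N(\Lambda)\ll(L/K)\,\theta_{N/K}(\Lambda)$.
\item[(d)] There is $A=A(n)\ge1$ such that $\theta_N(\Lambda(v))\ge2/\hgt(v)$
whenever $\Lambda(v)$ is thin at $AN$.
\end{enumerate}
\end{lemma}

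\begin{proof}
Let $\lambda_j$ be the successive minima. We use a reduced basis $b_j$, for which
$\|\sum_ja_jb_j\|\asymp\max_j|a_j|\lambda_j$ and the covolume is
$\asymp\prod_j\lambda_j$; see \cite{Cas59}. In these coordinates one sees that
\begin{equation}\label{eq:minima}
\rho_N(\Lambda)\asymp\prod_j(1+N/\lambda_j).
\end{equation}

In (a), distinct dual vectors are at distance at least $L/N$, so a packing bound
and Lemma~\ref{lem:laplace} apply. In (b), the points of norm at most $2^mN$ lie
in a coordinate box of comparable cardinality with all sides $\gg L$. The
polynomial vanishes on a fraction $O(\deg P/L)$ of this box, and we sum over
$m\ge0$. In (c), replacing $N$ by $N/K$ changes each factor in \eqref{eq:minima}
by at most $K$. The factor with $j=n-1$, if present, is at most $1+L$. Hence
$\rho_N(\Lambda)\ll LK^{n-2}\rho_{N/K}(\Lambda)$. Finally,
$\hgt(v)\theta_N(\Lambda(v))\asymp\prod_j(1+\lambda_j/N)$, which gives (d).
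\end{proof}

\subsection{Compression of the scales}

\begin{lemma}[Lowering a common scale]\label{lem:lowering}
Let $G$ be a smooth integral $e$-linear form with $1\le e\le n$, and let
$1\le M\le N$. Then
\[
Z_G(N)\le Z_G(M)+
\begin{cases}
O(M^{e-n}),&e<n,\\
O(\log2N),&e=n,
\end{cases}
\]
where the implied constants depend only on $n$.
\end{lemma}

\begin{proof}
First let $N\le2M$, and lower the scales from $N$ to $M$ one at a time. When the
$i$th scale is lowered, fix the other blocks. If $C_i\ne0$, the sum over $x_i$ is
a value of $\theta$ on $\Lambda(C_i)$, and Lemma~\ref{lem:laplace} shows that it
does not decrease. By Lemma~\ref{lem:geometry}(a) and the dimension bound, the
tuples with $C_i=0$ contribute $O(M^{-e(n-1)}M^{en-n})=O(M^{e-n})$. There are no
such tuples when $e=1$. The general case follows by summing over dyadic steps.
\end{proof}

A zero with a vanishing small block can outweigh all other zeros, so the common
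scale cannot be lowered past a smaller block indiscriminately. We freeze the
smaller blocks and release each one when the common scale reaches it. Let
$S^{\to}$ be the set of integer zeros of $F$ for which $F_1,\ldots,F_{d-1}$ are
smooth. It contains every zero that represents a point of $U$.

\begin{proposition}[Scale compression]\label{prop:compression}
If $1\le N_1\le\cdots\le N_d$ and $1\le K\le N_2/N_1$, then
\[
Z(S^{\to};\bN)\le Z^\circ(N_1,KN_1,\ldots,KN_1)+O(1/K).
\]
\end{proposition}

\begin{proof}
For $1\le k\le d-1$, put
\[
\Phi_k(M)=\sum_{\substack{x_1,\ldots,x_k\\F_1,\ldots,F_k\text{ smooth}}}
Z_{F_k}(M)\prod_{i=1}^kN_i^{-(n-1)}\rho_{N_i}(x_i).
\]
Thus $Z(S^\to;\bN)=\Phi_{d-1}(N_d)$. The weights of the frozen blocks have total
mass $O(N_1\cdots N_k)$, and $F_k$ has $d-k<n$ blocks. So
Lemma~\ref{lem:lowering} gives
\begin{equation}\label{eq:phi}
\Phi_k(N)\le\Phi_k(M)+O(N_1\cdots N_kM^{d-k-n})\qquad(1\le M\le N).
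\end{equation}
For $k\ge2$, take $N=N_{k+1}$ and $M=N_k$. The error is $O(N_1/N_k)=O(1/K)$.
Dropping the condition on $F_k$ gives $\Phi_k(N_k)\le\Phi_{k-1}(N_k)$. Iterating,
we find that $Z(S^\to;\bN)\le\Phi_1(N_2)+O(1/K)$.

Apply \eqref{eq:phi} once more with $k=1$ and $M=KN_1$. The error is
$O(N_1(KN_1)^{d-1-n})=O(1/K)$. Every zero counted by $\Phi_1(KN_1)$ has
$x_1\ne0$. Those in which another block vanishes contribute
$O(N_1(KN_1)^{d-1-n})$ as well.
\end{proof}

\subsection{Nearly equal scales}
When the scales are close to one another, it is enough to require that the blocks
be nonzero.

\begin{lemma}[Nearly cubical boxes]\label{lem:mild}
There is $c_0>0$ with the following property. Suppose that $M=\min_iN_i\ge1$ and
$\max_iN_i\le M^{1+c_0}$. Then the zeros with nonzero blocks and some $C_i=0$
contribute $O(M^{-1/4})$ to $Z^\circ(\bN)$, and
\[
Z^\circ(\bN)\le Z^\circ(M)+O(1)\ll\log2M.
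\]
\end{lemma}

\begin{proof}
Put $N=\max_iN_i$. By Lemma~\ref{lem:geometry}(c) and Pila's theorem, the first
contribution is
\[
\ll N\cdot M^{-(n-1)(d-1)}N^{n(d-2)-1/3}.
\]
This equals $M^{d-n-1/3}$ when $N=M$, so it is $O(M^{-1/4})$ if $c_0$ is small.

As long as a largest scale $N_i$ exceeds $M$, replace it by
$N_i'=\max\{M,N_i/2\}$. For $C_i\ne0$, Lemma~\ref{lem:laplace} gives
\[
N_i^{-(n-1)}\bigl(\rho_{N_i}(\Lambda(C_i))-1\bigr)
\le(N_i')^{-(n-1)}\bigl(\rho_{N_i'}(\Lambda(C_i))-1\bigr)+(N_i')^{-(n-1)}.
\]
Summed over the other blocks, the last term is
$O(N_i^{-(n-1)}\prod_{j\ne i}N_j)=O(M/N_i)$. Each step therefore costs
$O(M/N_i+M^{-1/4})$. There are $O(\log2M)$ steps, with total cost $O(1)$.
Finally, $Z^\circ(M)\le Z_F(M)\ll\log2M$ by Lemma~\ref{lem:lowering}.
\end{proof}

For thin lattices, lowering a scale produces a strict gain.

\begin{lemma}[Gain from thin lattices]\label{lem:gain}
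Fix $i$, scales $N_j\ge1$, and $1\le L\le K\le N_i$. Let $\bN'$ be obtained from
$\bN$ by dividing $N_i$ by $K$. Let $\mathcal E$ be a set of tuples
$(x_j)_{j\ne i}$ of nonzero vectors, and put
\[
\mu=\sum_{\mathcal E}\prod_{j\ne i}N_j^{-n}\rho_{N_j}(x_j)\ll1.
\]
To each tuple in $\mathcal E$, attach a lattice of solutions $x_i$ of $F=0$ that
has rank at most $n-1$ and is thin at $N_i/L$. The resulting set $S$ of zeros
satisfies
\[
Z(S;\bN)\ll\frac LK\Bigl(Z^\circ(\bN')+\mu K^{n-1}\frac{N_1\cdots N_d}{N_i^n}\Bigr).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:thick}(c) to each lattice. At the scales $\bN'$, its nonzero
points are counted by $Z^\circ(\bN')$, and the origin gives the second term.
\end{proof}

\section{Cofactor height induction}\label{sec:heights}

By Lemma~\ref{lem:thick}(a), a thick fiber contributes about $1/\hgt(C)$. Set
\[
W=N^{d-1}/\hgt(C)\quad\text{if }C\ne0,\qquad W=0\quad\text{if }C=0.
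\]
Then $W\le N^{d-1}$. This section shows that $W$ is uniformly integrable.

\begin{proposition}[Cofactor height tail]\label{prop:tail}
For all $N,Q\ge1$, we have $\E_N[W;\,W>Q]\ll Q^{-c}$.
\end{proposition}

Local densities handle the range $W\le N$. Beyond it, we follow the heights of
the contractions $F_0,F_1,\ldots,F_{d-1}$. At each contraction, we show that a
large drop in height is unlikely unless the new block lies on one of a few
hyperplanes. We begin by disposing of such exceptional sets.

\subsection{Exceptional hypersurfaces}

\begin{lemma}[Avoiding a hypersurface]\label{lem:avoid}
Fix $1\le k\le d-1$ and $\delta\ge1$. For each $(x_1,\ldots,x_{k-1})$ with
$F_{k-1}$ smooth, choose a nonzero homogeneous polynomial $P$ on $\C^n$ of degree
at most $\delta$. Then, uniformly in these choices,
\[
\E_N[W;\ W>N,\ F_{k-1}\text{ smooth},\ P(x_k)=0]\ll_\delta N^{-c}.
\]
\end{lemma}

\begin{proof}
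We may assume that $N$ is large. Call a hyperplane $E\subseteq\{P=0\}$
\emph{exceptional}. There are at most $\delta$ of them. First discard those $\by$
for which, for some exceptional $E$, we have $x_k\in E$ and the bilinear form
\begin{equation}\label{eq:bilinear}
F_{k-1}(\,\cdot\,,x_{k+1},\ldots,x_{d-1},\,\cdot\,)\quad\text{on }E\times\C^n
\end{equation}
has rank at most one. By Lemma~\ref{lem:geometry}(d) and the dimension bound,
they have probability $O(N^{-1}N^{-(n-1)})$. Their contribution is
$O(N^{d-1-n})=O(1/N)$.

Fix a small $\gamma>0$ and put
\[
Y=N^{1-\gamma},\qquad L=N^{\gamma/(2n)},\qquad\bN=(N,\ldots,N,Y).
\]
We choose $\gamma\le1/(2n)$ so small that Lemma~\ref{lem:mild} applies to all
scales in $[N^{1-2\gamma},N]$. If $W>N$, then $\hgt(C)<N^{n-2}$, so
$Y^{n-1}/\hgt(C)\ge2$. Lemma~\ref{lem:laplace} now gives
\[
Y^{-(n-1)}\bigl(\rho_Y(\Lambda(C))-1\bigr)\ge\frac1{2\hgt(C)}.
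\]
The remaining expectation is therefore $O(Z(S;\bN))$, where $S$ consists of the
zeros $(\by,x_d)$ with $x_d\ne0$ and $\by$ in the remaining event. All blocks of
these zeros are nonzero.

Let $\Lambda$ be the lattice of solutions $x_k$ when all other blocks, including
$x_d$, are fixed. It is $\Lambda(C_k)$ or $\Z^n$. We split $S$ into three parts.

Suppose that $\Lambda$ is thin at $N/L$, so that $\Lambda\ne\Z^n$.
Lemma~\ref{lem:gain} with $i=k$ and $K=L^2$, together with
Lemma~\ref{lem:mild}, bounds this part by
\[
O\bigl(L^{-1}(\log N+L^{2(n-1)}Y/N)\bigr)=O(L^{-1}\log N).
\]

Suppose next that $\Lambda$ is thick at $N/L$ and that $P$ does not vanish
identically on it. By Lemma~\ref{lem:thick}(b), this part is
$O(L^{-1}(Z^\circ(\bN)+1))=O(L^{-1}\log N)$. The added $1$ accounts for $x_k=0$.

In the last part, $\Lambda$ spans an exceptional hyperplane $E$, and we may treat
the at most $\delta$ choices of $E$ separately. Then $x_k\in E$ and
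\[
F_{k-1}(E,x_{k+1},\ldots,x_d)=0.
\]
Now fix $\by$. Since \eqref{eq:bilinear} has rank at least two, this equation
confines $x_d$ to a lattice of rank at most $n-2$. Every point of that lattice
solves $F=0$, because $x_k\in E$. Apply Lemma~\ref{lem:gain} with $i=d$, with $1$
in place of $L$, and with $K=N^\gamma$. The condition $x_k\in E$ gives
$\mu\ll1/N$. We obtain
\[
O\bigl(N^{-\gamma}(\log N+N^{2\gamma(n-1)-1})\bigr)=O(N^{-\gamma}\log N).
\qedhere
\]
\end{proof}

\subsection{The height after one contraction}
Let $u\colon\Z^n\to\Z^m$ be an injective linear map. Write $e_1\mid e_2\mid\cdots$
for its elementary divisors and $s_1\ge s_2\ge\cdots$ for its singular values.
The quantity
\begin{equation}\label{eq:defect}
D(u)=\frac{e_2}{e_1}\cdot\frac{s_1}{s_2}\asymp\frac{\hgt(u)^2}{\hgt(\wedge^2u)}
\end{equation}
measures how close $u$ is to rank one, at all places together.

\begin{lemma}[One-step height bound]\label{lem:step}
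Suppose that $\|u\|\ll N^d$, and put $h(x)=N\hgt(u)/\hgt(ux)$ for $x\ne0$. There
is a union $\mathcal H$ of $O(N^\eps)$ hyperplanes, containing the origin, such
that for every $t>0$,
\[
\E_N[h(x);\ h(x)\ge t,\ x\notin\mathcal H]\ll N^\eps\min\{1,D(u)/t\}.
\]
\end{lemma}

\begin{proof}
We may assume that $g(u)=e_1=1$. For $0<\|x\|\le N$, we have
$1\le h(x)\le N\|u\|$. Write $x$ as a multiple of a primitive vector $x'$, and
let $q=g(ux')$. Then $q\mid e_n$. Classify $x'$ by $q$ and by dyadic ranges
\[
h_0\le h(x')<2h_0,\qquad N'/2<\|x'\|\le N',\qquad N'=2^{-j}N.
\]
The divisor bound shows that there are $O(N^\eps)$ classes. Each class lies in the
intersection of the lattice $\{x':q\mid ux'\}$ with the convex body
\[
\{\|x'\|\le N',\ \|ux'\|\le\tau N's_1\},\qquad\tau=\frac{qN\|u\|}{N'h_0s_1}
\asymp\frac{qN}{N'h_0}.
\]
If this intersection does not span $\R^n$, put a hyperplane containing it into
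$\mathcal H$. Add one arbitrary hyperplane as well.

If it spans, its cardinality is at most a constant times the volume of the body
divided by the index of the lattice. The volume is
$O((N')^n\tau\min\{1,\tau s_1/s_2\})$, and the index is at least
$q^2/\gcd(q,e_2)$. Each $x'$ has $O(N/N')$ multiples of norm at most $N$. The
class therefore accounts for
\[
\ll\frac N{N'}(N')^n\,\frac\tau q\min\Bigl\{1,\frac{\tau D(u)}q\Bigr\}
\ll\Bigl(\frac N{N'}\Bigr)^3\frac{(N')^n}{h_0}\min\Bigl\{1,\frac{D(u)}{h_0}\Bigr\}
\le\frac{N^n}{h_0}\min\Bigl\{1,\frac{D(u)}{h_0}\Bigr\}
\]
vectors $x$, since $n\ge3$. Multiply by $h_0N^{-n}$ and sum over the classes with
$2h_0>t$.
\end{proof}

\subsection{The tail bound}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
First suppose that $1\le t\le N$ and $t\le W<2t$. Then $q=g(C)$ satisfies
$q\ll t$ and $\|C(\by/N)\|\le q/t$. Fix $q$ and a residue class of $\by$ modulo
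$q$. The cubes of side $q/N$ centered at the points $\by/N$ of this class have
disjoint interiors. They lie in a fixed bounded set, and on them
$\|C\|\le q/t+O(q/N)\ll q/t$. Lemma~\ref{lem:local} gives
\[
\Pr\nolimits_N(t\le W<2t)\ll\sum_{q\ll t}\varpi(q)(q/t)^{n-\eps}\ll t^{1-n+\eps}.
\]
Hence $\E_N[W;\,Q<W\le N]\ll Q^{-1/2}$. Since $W\le N^{d-1}$, it remains to prove
\begin{equation}\label{eq:far}
\E_N[W;\,W>N]\ll N^{-c}.
\end{equation}

Let $u_k$ denote the linear map $x_k\mapsto F_k$, which is determined by
$x_1,\ldots,x_{k-1}$. It is injective when $F_{k-1}$ is smooth, by
Lemma~\ref{lem:geometry}(a). In that case, call $x_k$ \emph{bad} if it lies in
the set $\mathcal H$ attached to $u_k$ by Lemma~\ref{lem:step}, or if $F_k$ is not
smooth. The forms that are not smooth are the common zeros of a fixed finite set
of homogeneous polynomials. By Lemma~\ref{lem:geometry}(b), the bad vectors thus
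lie on $O(N^\eps)$ hypersurfaces of bounded degree. Apply Lemma~\ref{lem:avoid}
to each of these, at the first index with a bad block. This shows that tuples
with a bad block contribute $O(N^{-c})$ to \eqref{eq:far}.

For the other tuples, put $h_k=N\hgt(F_{k-1})/\hgt(F_k)$, so that
\[
W=h_1\cdots h_{d-1}/\hgt(F)\le h_1\cdots h_{d-1}.
\]
We claim that for every $\eta>0$ there is $c(\eta)>0$ such that
\begin{equation}\label{eq:sieve-use}
\E_N[\min\{1,D(u_k)N^{-\eta}\};\ F_{k-1}\text{ smooth}]\ll_\eta N^{-c(\eta)}.
\end{equation}
For $k=1$ this is clear, since $u_1$ is fixed. For $k\ge2$, the entries of
$\wedge^2u_k$ are forms of degree $2(k-1)$ in $(x_1,\ldots,x_{k-1})$. At a common
zero of these forms, $C$ vanishes for all $x_k$ in a hyperplane. By
Lemma~\ref{lem:geometry}(a), their common zeros therefore have codimension at
least $n-1\ge2$. Now \eqref{eq:defect} gives
$D(u_k)\ll N^{2(k-1)}/\hgt(\wedge^2u_k)$. Lemma~\ref{lem:sieve} shows that
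$D(u_k)\ll N^{\eta/2}$ outside an event of probability $O(N^{-c})$, with $c$
depending on $\eta$. This proves \eqref{eq:sieve-use}.

Set $\eta_{d-1}=1/d$, and choose successively $0<\eta_{k-1}\le\eta_k$ with
$d\eta_{k-1}\le c(\eta_k)/2$. If $W>N$, there is a least $k$ with
$h_k\ge N^{\eta_k}$. For this $k$,
\[
h_1\cdots h_{k-1}\le N^{c(\eta_k)/2}.
\]
Integrate out $x_{d-1},\ldots,x_{k+1}$ in this order. By Lemma~\ref{lem:step} with
$t=1$, each factor $h_j$ contributes $O(N^\eps)$. Integrating out $x_k$
contributes $O(N^\eps\min\{1,D(u_k)N^{-\eta_k}\})$. By \eqref{eq:sieve-use}, the
total is $O(N^{d\eps-c(\eta_k)/2})$. Taking $\eps$ small proves \eqref{eq:far}.
\end{proof}

\section{Gaussian asymptotics and rational points}\label{sec:asymptotics}

\subsection{The benchmark sum}
For scales $N_1,\ldots,N_{d-1}\ge1$ and a set $\mathcal G$ of integer tuples
$\by$ with $C\ne0$, put
\[
w(\by)=\prod_{i<d}N_i^{-(n-1)}\rho_{N_i}(x_i),\qquad
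\Sigma(\mathcal G)=\sum_{\by\in\mathcal G}\frac{w(\by)}{\hgt(C)}.
\]

\begin{lemma}[Mean inverse height]\label{lem:mean}
Let $\min_{i<d}N_i\to\infty$. If $\mathcal G$ contains all integer points of a
fixed nonempty Zariski-open set, then $\liminf\Sigma(\mathcal G)\ge\fS\fJ$. If the
ratios $N_i/N_j$ stay bounded, then $\limsup\Sigma(\mathcal G)\le\fS\fJ$ for every
$\mathcal G$. At equal scales, $\Sigma(\mathcal G)\ll1$ uniformly.
\end{lemma}

\begin{proof}
Put $\widetilde C=C/(N_1\cdots N_{d-1})$ and $\widetilde W=g(C)/\|\widetilde C\|$.
Then $\Sigma(\mathcal G)$ is the sum of $\widetilde W$ against the weights
$\prod_{i<d}N_i^{-n}\rho_{N_i}(x_i)$, whose total mass tends to $1$. Since
$g(C)=\sum_{q\mid C}\varphi(q)$, the bounded function
\[
f_Q=\sum_{\substack{q\le Q^2\\q\mid C}}\varphi(q)\min\{Q,\|\widetilde C\|^{-1}\}
\]
is at most $\widetilde W$ when $C\ne0$. Riemann sums in each residue class show
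that its weighted sum converges to
\[
\sum_{q\le Q^2}\varphi(q)\varpi(q)
\int e^{-\pi\|\by\|^2}\min\{Q,\|C(\by)\|^{-1}\}\dd\by.
\]
This increases to $\fS\fJ$ as $Q\to\infty$. A fixed proper subvariety has weight
$O(1/\min_iN_i)$, so the lower bound follows.

We have $f_Q=\widetilde W$ unless $\widetilde W>Q$ or $\|\widetilde C\|>Q$.
Suppose that the ratios are bounded, and let $N=\max_{i<d}N_i$. Dominate the
Gaussian weights by a rapidly convergent sum of uniform measures on balls of
radius $2^mN$. Proposition~\ref{prop:tail} then shows that the tuples with
$\widetilde W>Q$ contribute $O(Q^{-c})$, where the constant depends on the ratios.
Those with $\widetilde W\le Q$ and $\|\widetilde C\|>Q$ contribute $O(1/Q)$, by
Gaussian decay. This proves the upper bound. Taking $Q=1$ gives the last
assertion.
\end{proof}

\subsection{Comparison with the benchmark}

\begin{proposition}[The nearly cubical box]\label{prop:cube}
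We have $Z^\circ(N)\ll1$ for $N\ge1$. For each $K\ge1$,
\[
\limsup_{M\to\infty}Z^\circ(M,KM,\ldots,KM)\le\fS\fJ+O(K^{-1/(2n)}).
\]
\end{proposition}

\begin{proof}
For the first assertion, split the sum according to $\by$. The terms with $C=0$
contribute $O(1)$ by Lemma~\ref{lem:mild}. Those with $\Lambda(C)$ thick at $N$
contribute $O(1)$ by Lemmas~\ref{lem:thick}(a) and~\ref{lem:mean}. To the rest,
apply Lemma~\ref{lem:gain} with $i=d$ and $L=1$, followed by
Lemma~\ref{lem:mild}. For any fixed $K_0\ge1$ and all large $N$, we get
\[
Z^\circ(N)\le\frac{A_0}{K_0}Z^\circ(N/K_0)+O_{K_0}(1),
\]
where $A_0\ge1$ does not depend on $K_0$. Take $K_0=2A_0$ and iterate. Since
$Z^\circ$ is bounded on compact intervals of scales, the first assertion follows.

For the second, put $N=KM$ and $L=K^{1/(2n)}$. The terms with $C=0$ tend to zero.
For the terms with $\Lambda(C)$ thin at $N/L$, apply Lemma~\ref{lem:gain} with
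$L^2$ in place of $K$. When $M$ is large, $Z^\circ(\bN')=O(1)$ uniformly in $K$, by
Lemma~\ref{lem:mild} and the first assertion. These terms therefore contribute
\[
O\bigl(L^{-1}(1+L^{2(n-1)}/K)\bigr)=O(1/L).
\]
By Lemmas~\ref{lem:thick}(a) and~\ref{lem:mean}, the remaining terms contribute at
most $(1+O(1/L))(\fS\fJ+o(1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Inequality \eqref{eq:compression} follows from
Proposition~\ref{prop:compression}. The set $U$ and the product $\fS\fJ$ are
unaffected by relabeling the blocks, so we may always sort the scales. Taking
$K=1$ and using Proposition~\ref{prop:cube} gives $Z_U(\bN)\ll1$ when all
$N_i\ge1$. Smaller scales are covered as well, because
$N^{-(n-1)}\rho_N(x)\ll\rho_1(x)$ for $N\le1$ and $x\in\Z^n\setminus\{0\}$.

Consider a separated sequence with $N_1\le\cdots\le N_d$.
Propositions~\ref{prop:compression} and~\ref{prop:cube}, with $K$ fixed and
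arbitrarily large, give
\begin{equation}\label{eq:upper}
Z_V(\bN)\le Z(S^\to;\bN)\le\fS\fJ+o(1).
\end{equation}

For the lower bound, choose a multihomogeneous polynomial $P$, of positive degree
in each block, that vanishes on $X\setminus V$ but not on $X$. Let $\mathcal G$
consist of those $\by$ for which $F_1,\ldots,F_{d-1}$ are smooth and
$P(\by,\cdot)$ does not vanish identically on $C^\perp$. Since $X$ is irreducible
and surjects onto the first $d-1$ factors, these conditions hold on a nonempty
Zariski-open set. Put
\[
\Sigma_N=\sum_{\by\in\mathcal G}w(\by)\,\theta_N(\Lambda(C)).
\]
Fix $L\ge1$, and let $N'=N_d/(AL)$ with $A$ as in Lemma~\ref{lem:thick}(d). The
scales $(N_1,\ldots,N_{d-1},N')$ are also separated and eventually sorted.
Lemmas~\ref{lem:mean} and~\ref{lem:laplace}, together with \eqref{eq:upper}, give
\begin{equation}\label{eq:squeeze}
\fS\fJ-o(1)\le\Sigma(\mathcal G)\le\Sigma_{N_d}\le\Sigma_{N'}\le\fS\fJ+o(1).
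\end{equation}

It remains to remove the zeros of $P$ from $\Sigma_{N_d}$. If $\Lambda=\Lambda(C)$
is thin at $N_d/L=AN'$, then
\[
\theta_{N_d}(\Lambda)\le\theta_{N'}(\Lambda)\le2\bigl(\theta_{N'}(\Lambda)-1/\hgt(C)\bigr).
\]
By \eqref{eq:squeeze}, these lattices contribute at most
$2(\Sigma_{N'}-\Sigma(\mathcal G))=o(1)$. In each other lattice,
Lemma~\ref{lem:thick}(b) shows that $P$ vanishes on a fraction $O(1/L)$ of the
Gaussian mass. Hence $Z_V(\bN)\ge\fS\fJ-O(1/L)-o(1)$. Letting $L\to\infty$ proves
\eqref{eq:limit}.
\end{proof}

\subsection{Points of bounded height}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Z_V^{\mathrm{prim}}$ be the part of $Z_V$ with primitive blocks. M\"obius
inversion gives
\[
Z_V^{\mathrm{prim}}(\bN)=\sum_{a_1,\ldots,a_d\ge1}
\Bigl(\prod_{i=1}^d\frac{\mu(a_i)}{a_i^{n-1}}\Bigr)Z_V(N_1/a_1,\ldots,N_d/a_d).
\]
By Theorem~\ref{thm:comparison} and dominated convergence,
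$Z_V^{\mathrm{prim}}$ is bounded and tends to $\fS\fJ/\zeta(n-1)^d$ along
separated sequences.

Let $\nu$ be the measure on $[0,\infty)^d$ that places mass $1/H(x)$ at
$(\log\|x_1\|,\ldots,\log\|x_d\|)$ for each $x\in V(\Q)$. Put
\[
k(s)=\prod_{i=1}^d2\exp\bigl((n-1)s_i-\pi e^{2s_i}\bigr)\qquad(s\in\R^d).
\]
Each rational point has $2^d$ primitive representatives, so
\[
\int k(s-r)\dd\nu(s)=Z_V^{\mathrm{prim}}(e^{r_1},\ldots,e^{r_d})\qquad(r\in\R^d).
\]
It follows that $\nu$ gives uniformly bounded mass to unit cubes. The kernel $k$
decays exponentially and has integral $\kappa^d$. Its Fourier transform is a
product of nonzero values of the gamma function and powers of $\pi$.

Translate $\nu$ by $-r$, where the scales $e^{r_i}$ run through a separated
sequence, and let $\nu_\infty$ be any vague limit. Bounded shifts preserve
separation, so $\int k(s-r')\dd\nu_\infty(s)=\fS\fJ/\zeta(n-1)^d$ for every $r'$.
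Put
\[
\tau=\frac{\fS\fJ}{\kappa^d\zeta(n-1)^d}.
\]
For a continuous compactly supported $f$, the function $f*\nu_\infty-\tau\int f$
is bounded and is annihilated by convolution with $k(-\,\cdot\,)$. Wiener's theorem
\cite[Theorem~9.3]{Rud91} says that a bounded function annihilated by an integrable
kernel with nowhere vanishing Fourier transform is zero. Thus $\nu_\infty$ is
$\tau$ times Lebesgue measure, and the translates of $\nu$ converge to this
measure along every separated sequence.

Let $T=(\log B)/(n-1)$, and define
\[
\Psi(s)=\mathbf 1_{[0,1)^{d-1}}(s_1,\ldots,s_{d-1})\,
\mathbf 1_{s_1+\cdots+s_d\le0}\ e^{(n-1)(s_1+\cdots+s_d)}.
\]
This function is continuous almost everywhere, decays exponentially, and has
integral $1/(n-1)$. Splitting the first $d-1$ coordinates into unit cubes gives
\[
\frac1B\#\{x\in V(\Q):H(x)\le B\}
=\sum_{\substack{j\in\Z_{\ge0}^{d-1}\\j_1+\cdots+j_{d-1}\le T}}
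\int\Psi(s-r_j)\dd\nu(s),
\]
where $r_j=(j_1,\ldots,j_{d-1},T-j_1-\cdots-j_{d-1})$. Each integral is $O(1)$,
and the integrals tend to $\tau/(n-1)$ along separated sequences. There are
$(1+o(1))T^{d-1}/(d-1)!$ terms. For fixed $R$, only $O_R(T^{d-2})$ of the vectors
$r_j$ have a coordinate below $R$ or two coordinates within $R$ of each other.
The sum is therefore asymptotic to
\[
\frac{\tau}{n-1}\cdot\frac{T^{d-1}}{(d-1)!}
=\frac{\tau(\log B)^{d-1}}{(d-1)!\,(n-1)^d}.
\]
By Proposition~\ref{prop:peyre}, this is \eqref{eq:main}.
\end{proof}

\appendix

\section{A sieve for heights}\label{app:sieve}

The geometric sieve is usually stated for large common prime factors
\cite{Eke91,Poo03}. We need a version for the whole greatest common divisor,
together with the real place.

\begin{lemma}[Typical height of a polynomial map]\label{lem:sieve}
Let $P=(P_1,\ldots,P_m)$ be integral forms of degree $\delta\ge1$ in $r$
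variables, whose common zeros have codimension at least two. For each $\eta>0$
there is $c>0$ such that all but a proportion $O_{P,\eta}(N^{-c})$ of the points
$t\in\Z^r\cap[-N,N]^r$ satisfy $P(t)\ne0$ and $\hgt(P(t))>N^{\delta-\eta}$.
\end{lemma}

\begin{proof}
A unimodular change of variables enlarges the box by a bounded factor. After
making one, we may assume that $t_r^\delta$ has a coefficient $a\ne0$ in $P_1$.
Write $t=(t',t_r)$. It suffices to bound the proportions of $t$ with
$|P_1(t)|\le N^{\delta-\eta/2}$, and with $P(t)\ne0$ and $g(P(t))\ge N^{\eta/2}$.
For distinct integers $z_0,\ldots,z_\delta$, Lagrange interpolation gives
\begin{equation}\label{eq:lagrange}
a=\sum_{i=0}^\delta\frac{P_1(t',z_i)}{\prod_{j\ne i}(z_i-z_j)}.
\end{equation}
Consequently, for fixed $t'$, the solutions of $|P_1|\le N^{\delta-\eta/2}$ are
covered by $\delta$ intervals of length $O(N^{1-\eta/(2\delta)})$. This handles
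the first event.

The forms $P_j$ have no common factor, so the ideal they generate contains a
nonzero integral polynomial $R(t')$. It vanishes on a proportion $O(1/N)$ of the
box. For any other $t'$, the number $g(P(t))$ divides $R(t')$ and so has only
$O(N^\eps)$ possible values. Fix such a value $q\ge N^{\eta/2}$. If $q$ divides
$P_1(t',z_i)$ for all $i$, then \eqref{eq:lagrange} shows that
$q\mid a\prod_{i<j}(z_i-z_j)$. An interval of length less than
$(q/|a|)^{1/\delta^2}$ therefore contains at most $\delta$ integers $t_r$ with
$q\mid P_1(t)$. These integers form a proportion
$O(N^{-\eta/(2\delta^2)}+N^{-1})$ of the range. Summing over $q$ and taking $\eps$
small completes the proof.
\end{proof}

\end{document}
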